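\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Almost all differential equations are strongly minimal]{Almost all differential equations with integer coefficients are strongly minimal}
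\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Hilbert's irreducibility theorem for nonlinear differential equations. In each order $h\ge2$ and degree $d\ge2$, for a density one set of polynomials $F$ with integer coefficients, the equation $F(x,x',\dots,x^{(h)})=0$ is strongly minimal and its distinct nonconstant solutions are algebraically independent. The same holds for polynomial systems. For systems we also find a condition on the terms of top degree which controls the invariant subvarieties and the relations between solutions, for arbitrary lower terms over any differential field. As a consequence we answer Jaoui's question on the internal structure and orthogonality of generic vector fields on affine space.
\end{abstract}

\maketitle

\section{Introduction}

Consider an equation
\begin{equation}\label{eq:scalar}
F(x,x',\dots,x^{(h)})=0,
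\end{equation}
where $F$ is an absolutely irreducible polynomial over a differential field of characteristic zero. The equation is \emph{strongly minimal} if its solutions in a saturated differentially closed field cannot be split into two infinite definable sets. Concretely, over any differential field containing the coefficients, each solution generates a differential field of transcendence degree $0$ or $h$. The same definition applies to a polynomial system $x'=f(x)$ in $n$ unknowns, with $n$ in place of $h$. Strong minimality is a form of irreducibility: no auxiliary functions can reduce the order of the equation, short of solving it outright.

Poizat \cite{Poizat} asked whether a general equation has this property. In order at least two, the known results are of two kinds.
\begin{enumerate}
\item Special equations have been treated by methods adapted to each. These include Poizat's equation and equations of Li\'enard type \cite{MMP,FJMN}, Manin kernels \cite{Hr}, the Painlev\'e equations \cite{NP}, Schwarzian equations \cite{FS,CFN}, and Lotka--Volterra systems \cite{DN}.
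\item Equations with independent transcendental coefficients have been treated in every order. DeVilbiss and Freitag \cite{DF} proved that \eqref{eq:scalar} is strongly minimal when its coefficients are differentially independent and its degree is large; degree six suffices by \cite{FJM2}. They conjectured that degree two suffices, and that distinct solutions are independent. Jaoui proved strong minimality and geometric triviality for systems with algebraically independent complex coefficients, first in the plane \cite{J1} and then in all dimensions and degrees $n,d\geq 2$ \cite{J2}. He asked whether such systems have no nontrivial self-correspondences, and whether general pairs of them are orthogonal \cite[\S1.5]{J2}.
\end{enumerate}

The theorems in (2) discard countably many hypersurfaces in the space of coefficients, and with them every equation defined over a number field. This loss cannot be repaired formally. There are families whose generic member is strongly minimal although no member with rational parameters is (Example \ref{ex:fail}). We show that the full families of given order and degree do not behave in this way.

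\subsection{Method and results}

Solutions are \emph{independent} over $K$ if the differential fields they generate are algebraically independent over $K$. Thin sets are meant in the sense of Hilbert's irreducibility theorem \cite[Chapter 3]{Serre}.

\begin{thm}\label{thm:main}
Let $h,d\ge2$ and let $k\subset\C$ be a number field. For every $F$ outside a thin subset of the space of polynomials of degree at most $d$ in $k[x_0,\dots,x_h]$, the following hold.
\begin{enumerate}
\item Equation \eqref{eq:scalar} is strongly minimal.
\item If $y_1,\dots,y_r$ are distinct nonconstant solutions, the $rh$ elements $y_i^{(j)}$, $0\le j<h$, are algebraically independent over $\C$.
\item Let $G$ be a second such polynomial, possibly of another order and degree. If nonconstant solutions $x$ of $F$ and $y$ of $G$ are not independent over $\C$, then $y=cx+\beta$ with $c,\beta\in\C$.
\end{enumerate}
Among the $F$ with integer coefficients in $[-B,B]$, the proportion excluded is $O(B^{-1/2}\log B)$.
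\end{thm}

The theorem comes from a criterion, Theorem \ref{thm:scalarcrit}, which can be tested on a given equation by a finite computation. We carry out the test for $(x''+1)^2+xx'+x^2=2$. The criterion also holds when the coefficients are algebraically independent complex numbers.

For systems there is a stronger statement, in which only the terms of top degree matter. Let $P=(P_1,\dots,P_n)$ be forms of degree $d\ge2$ in $n\ge2$ variables, and put $v_P=\sum P_i\,\partial/\partial x_i$. A \emph{Darboux point} is a point $[c]\in\PP^{n-1}$ with $P(c)=c$. Its \emph{exponents} are the $n-1$ eigenvalues of $I-dP(c)$ on the quotient by the line through $c$. Up to a factor $d-1$, these are the nontrivial Kowalevski exponents \cite{Yo}.

\begin{definition}
The tuple $P$ is \emph{admissible} if, over an algebraically closed field containing its coefficients,
\begin{enumerate}
\item[(A1)] $P(c)\neq0$ for all $c\ne0$;
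\item[(A2)] no exponent of a Darboux point is a nonnegative rational number;
\item[(A3)] no irreducible cone $Z\subset\A^n$ with $2\le\dim Z<n$ is invariant under $v_P$.
\end{enumerate}
\end{definition}

\begin{thm}\label{thm:leading}
Consider systems $x'=f(x)=P(x)+(\text{terms of lower degree})$ over arbitrary differential fields of characteristic zero, with $P$ admissible.
\begin{enumerate}
\item Over all differential field extensions, the irreducible invariant subvarieties of such a system are points, the whole space, and at most $(d^n-1)/(d-1)$ curves. The solutions not on these curves form a strongly minimal set.
\item Let $f_1,\dots,f_r$ be such systems over an algebraically closed differential field $K$, of any dimensions and degrees and not necessarily distinct. Assume that those of dimension two have no invariant curve. Let $a_i$ be a generic solution of $f_i$ over $K$. If $a_1,\dots,a_r$ are not independent over $K$, then $a_j=\Phi(a_i)$ for some $i\ne j$ and some invertible affine map $\Phi$ over $K$.
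\end{enumerate}
\end{thm}

Admissibility follows when the Galois group of the Darboux points and their exponents is large. This gives our third result.

\begin{thm}\label{thm:systems}
Let $n,d\ge2$ and $e\ge1$. Consider systems $x'=f(x)$ of dimension $n$ and degree $d$ whose tuple of coefficients
\begin{enumerate}
\item[(a)] lies in a number field $k$ and avoids a certain thin set; or
\item[(b)] consists of polynomials in $\C[t]$ of degree at most $e$, where $t'=1$, and avoids a certain proper Zariski closed set; or
\item[(c)] consists of algebraically independent complex numbers.
\end{enumerate}
Every such system is strongly minimal. Over any differential field $K$ containing its coefficients, distinct solutions which are not algebraic over $K$ are independent. Two such systems are orthogonal unless an affine change of variables takes one to the other.
\end{thm}

Case (c) answers Jaoui's question for vector fields on affine space, and reproves \cite[Theorem A]{J2}. The proofs of Theorems \ref{thm:leading} and \ref{thm:systems} use neither the degree of nonminimality nor the Zilber trichotomy.

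Several ingredients have a history. The study of an invariant curve through its branches at infinity underlies Poizat's example and Jouanolou's theorem \cite{Jou}. Coutinho and Pereira \cite{CP} reduce invariant subvarieties of a generic foliation to curves by permuting singular points and eigenvalues, and Lins Neto and Soares \cite{LS} exclude curves by an index formula. Coutinho and Menasch\'e Schechter \cite{CS} use the Galois action on singular points to exclude invariant curves of plane foliations over $\Q$. Lemma \ref{lem:axes} and Proposition \ref{prop:galois} adapt these ideas. Theorem \ref{thm:main}(1) also uses Jaoui's minimality criterion. For Theorem \ref{thm:main}(2), we realize self-correspondences as finite subsets of a torus, compute their traces, and apply the argument of Schur's multiplier theorem \cite[\S23]{Wie}.

\subsection{Organization}
Section \ref{sec:not} fixes notation and collects background. Section \ref{sec:crit} proves Theorem \ref{thm:leading}, Section \ref{sec:sys} proves Theorem \ref{thm:systems}, and Section \ref{sec:scalar} proves Theorem \ref{thm:main}. Section \ref{sec:exc} discusses the exceptional set and what remains open.

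\section{Notation and background}\label{sec:not}

All fields have characteristic zero. Solutions are taken in a sufficiently saturated differentially closed field with derivation $\delta$. A system $x'=f(x)$ over $K$ extends $\delta$ from $K$ to $K[x]$ by $\delta x_i=f_i$. A subvariety is \emph{invariant} if its ideal is stable under the derivation in question. The irreducible invariant subvarieties over $K$ are exactly the loci over $K$ of solutions. A solution is \emph{generic} if its locus is the whole space. Its type is \emph{minimal} if, over every larger differential field, each realization is generic or algebraic. Vector fields, such as $v_P$, are always linear over the ground field.

\begin{fact}[Hilbert, Cohen; see {\cite[\S\S3.3--3.4]{Serre}}]\label{fact:hilbert}
Let $k$ be a number field and $E/k(T_1,\dots,T_M)$ a finite Galois extension. Outside a thin subset of $k^M$, specializing $T$ gives a Galois extension of $k$ with the same group, acting in the same way on the roots of any finitely many prescribed polynomials split by $E$. Proper Zariski closed sets are thin, and so are finite unions of thin sets. A thin subset of $\Q^M$ has $O(B^{M-1/2}\log B)$ integer points in $[-B,B]^M$.
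\end{fact}

A zero of a vector field is \emph{nonresonant} if the eigenvalues of the linear part are linearly independent over $\Q$.

\begin{fact}[{\cite[Theorem C]{J2}}]\label{fact:jaoui}
Let $v$ be a regular vector field on a smooth irreducible complex variety of dimension at least two, whose zero set has codimension at least two. Suppose that $v$ has a nonresonant zero which lies on no proper irreducible invariant subvariety of positive dimension. Then the generic type of $v$ is minimal.
\end{fact}

\begin{fact}[\cite{FJM}]\label{fact:fjm}
Let $p$ be a stationary nonalgebraic type over a field of constants. If any two distinct realizations of $p$ are independent, then any finitely many distinct realizations are independent.
\end{fact}

\subsection{Nonresonant zeros}
Suppose that $\mu_1,\dots,\mu_m$ are distinct and that every permutation of them is induced by a field automorphism. Applying transpositions to a rational relation $\sum r_i\mu_i=0$ shows that all $r_i$ are equal. For such elements, therefore,
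\begin{equation}\label{eq:indep}
\textstyle\sum\mu_i\ne0\quad\Longrightarrow\quad \mu_1,\dots,\mu_m\text{ are linearly independent over }\Q.
\end{equation}

\begin{lemma}\label{lem:axes}
Let $v$ be a vector field on a smooth geometrically irreducible variety $X$ over $k$. Let $p\in X(k)$ be a nonresonant zero with eigenvalues $\mu_1,\dots,\mu_m$.
\begin{enumerate}
\item There are formal coordinates $\xi_i$ at $p$ over $k^{\alg}$, unique up to scalars, with $v\xi_i=\mu_i\xi_i$.
\item The formal germ at $p$ of an invariant subvariety, over any extension of $k^{\alg}$, is a union of coordinate subspaces.
\item If $\Gal(k^{\alg}/k(\mu_i))$ is transitive on the other eigenvalues, the Zariski closure of the $\xi_i$-axis is either an invariant curve or $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Poincar\'e's formal linearization. Distinct monomials in $\xi$ have distinct eigenvalues. Working modulo powers of the maximal ideal, we see that a $v$-stable ideal of the completed local ring is generated by monomials. The completion of a reduced variety is reduced, which gives (2).

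The closure $C$ in (3) is irreducible, invariant, and stable under $\Gal(k^{\alg}/k(\mu_i))$. The axis is not contained in the singular locus of $C$, so it lies on exactly one formal branch of $C$. That branch is a Galois-stable coordinate subspace of dimension $\dim C$. It is therefore the axis or the whole space.
\end{proof}

The next lemma is a form of Bott's vanishing argument \cite{Bott}. We use it to force invariant subvarieties through zeros.

\begin{lemma}\label{lem:bott}
Let $Y$ be an irreducible subvariety of positive dimension in a projective space over an algebraically closed field. Let $s_0,\dots,s_m$ and $\ell$ be linear forms, with $\ell|_Y\ne0$. Let $\dot s_0,\dots,\dot s_m$ be forms of degree $e$, and put $W_{ij}=s_i\dot s_j-s_j\dot s_i$. Suppose that a rational vector field $D$ on $Y$ satisfies
\[
D(s_j/s_i)=W_{ij}/(s_i^2\ell^{e-1})\qquad\text{whenever }s_i|_Y\ne0 .
\]
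Then the $W_{ij}$ have a common zero on $Y$.
\end{lemma}

\begin{proof}
Otherwise $D\ne0$, and the sets $U_{ij}=\{s_iW_{ij}\ne0\}$ cover $Y$. The form $\theta_{ij}=(s_i\dot s_i/W_{ij})\,d(s_j/s_i)$ is regular on $U_{ij}$ and takes the value $\dot s_i/(s_i\ell^{e-1})$ on $D$. Hence every term of the \v Cech cocycle
\[
d\log(s_{i'}/s_i)-\theta_{i'j'}+\theta_{ij}
\]
annihilates $D$. On a resolution $\tilde Y$, this cocycle represents $\pm c_1(\OO(1))$ in $H^1(\tilde Y,\Omega^1)$. Put $r=\dim Y$. Any $r$ forms annihilating $D$ have zero wedge product, so $c_1(\OO(1))^r=0$ in $H^r(\tilde Y,\Omega^r)$. This contradicts $\deg Y>0$.
\end{proof}

\subsection{Transverse valuations}
Let $\nu$ be a discrete valuation, trivial on $\Q$, of a differential field $E$. Write $\OO$ and $\mm$ for its ring and maximal ideal. We call $\nu$ \emph{transverse} if, for some $g\in\mm$, the derivation $\theta=g\delta$ satisfies
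\begin{equation}\label{eq:trans}
\theta a/a\equiv\nu(a)\pmod{\mm}\qquad\text{for all }a\in E^\times .
\end{equation}
In this case $\delta$ is continuous, \eqref{eq:trans} persists in the completion, and differentiation strictly increases the order of any pole.

\begin{lemma}\label{lem:trans}
\begin{enumerate}
\item Let $\tau$ be a uniformizer of $\nu$. Suppose that $D=g_0\delta$, with $g_0\in\OO$, preserves $\OO$ and that $D\tau$ is a unit. Then every extension of $\nu$ to a finite extension of $E$ is transverse.
\item Let $E$ be a differential field extension of an algebraically closed differential field $K$. Suppose that $E$ is the function field of a curve over $K$, and let $\nu$ be a place of $E/K$. Then either $\nu$ is transverse, or $\nu(\delta a)\ge\nu(a)$ for all $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After completion, the extension is an unramified extension, with ring $\OO_1$, followed by the adjunction of $\pi$ with $\pi^e=u\tau$ and $u\in\OO_1^\times$. The derivation $D$ preserves $\OO_1$. Put $\theta=(e\tau/D\tau)D$. Then $\theta\OO_1\subset\tau\OO_1$ and $\theta\pi/\pi\equiv1$. So $\theta$ maps $\OO_1[\pi]$ into its maximal ideal. Writing $a$ as a unit times a power of $\pi$ gives \eqref{eq:trans}.

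(2) Inside $K((\tau))$ we have $\delta=\delta_0+(\delta\tau)\,d/d\tau$ on $E$, where $\delta_0$ differentiates coefficients, because the two sides agree on $K(\tau)$. If $\nu(\delta\tau)\ge1$, the second alternative holds. Otherwise apply (1) with $g_0=1/\delta\tau$.
\end{proof}

\section{A sufficient criterion in terms of the leading form}\label{sec:crit}

Put $N=(d^n-1)/(d-1)$ and $\Aut(P)=\{A\in\GL_n: P(Ax)=AP(x)\}$.

\begin{lemma}\label{lem:darboux}
Suppose that $P$ satisfies \textup{(A1)} and has no zero exponent. Then $P(x)=x$ has $d^n$ solutions, all simple. There are $N$ Darboux points, and $\Aut(P)$ is finite.
\end{lemma}

\begin{proof}
There are no solutions at infinity. The matrix $dP-I$ equals $-I$ at the origin. At any other solution, its eigenvalues are $d-1$ and the negatives of the exponents. B\'ezout's theorem gives $d^n$ simple solutions, and each Darboux point accounts for $d-1$ of them.

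The ideal $(P_i-x_i)_i$ is thus radical. Since the $P_i$ form a regular sequence, its nonzero elements have degree at least $d$. So the solutions span $\A^n$, and $\Aut(P)$ permutes them faithfully.
\end{proof}

\subsection{Separatrices}
Let $f$ have admissible leading form $P$, and let $K$ be an algebraically closed differential field containing its coefficients. For each Darboux point $q$ we use the chart of its first nonzero coordinate. To simplify notation, say $q=(1:\bar u)$. Put
\[
z=1/x_1,\qquad u_j=x_j/x_1\ \ (j\ge2),\qquad \tilde f(z,u)=z^df(1/z,u/z),\qquad D=z^{d-1}\delta .
\]
The system becomes
\begin{equation}\label{eq:chart}
Dz=-z\tilde f_1,\qquad Du_j=\tilde f_j-u_j\tilde f_1 .
\end{equation}
Let $\gamma=P_1(1,\bar u)\ne0$. The Jacobian matrix of $Du$ with respect to $u$ at $(0,\bar u)$ is $-\gamma R$, where the eigenvalues of $R$ are the exponents of $q$.

Substitute $u=\psi(z)=\bar u+\sum_{i\ge1}\psi_iz^i$ in \eqref{eq:chart}. The coefficient of $z^i$ gives
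\begin{equation}\label{eq:rec}
\gamma(i-R)\psi_i=\text{a differential polynomial in $\bar u,\psi_1,\dots,\psi_{i-1}$ and the coefficients of $f$}.
\end{equation}
By (A2) there is a unique solution $\psi$. We call the formal curve $x=z^{-1}(1,\psi(z))$ the \emph{separatrix} at $q$. With $w=u-\psi(z)$ we have
\begin{equation}\label{eq:w}
Dw=-\gamma(R+R_1)w,
\end{equation}
where the entries of $R_1$ lie in the maximal ideal of $K[[z,w]]$.

\begin{lemma}\label{lem:pole}
Let $a$ be a solution in a differential field $E\supset K$. Suppose that $a$ has a pole at a transverse valuation $\nu$ which is trivial on $K$. Then, in the completion of $E$, the point $a$ lies on a separatrix. In particular $K(a)\subset K((z))$ with $\nu(z)>0$, and the residue field of $\nu|_{K(a)}$ is $K$.
\end{lemma}

\begin{proof}
Say $a_1$ is the first coordinate of least valuation, and evaluate $z,u$ at $a$. Then $z\in\mm$ and $u_j\in\OO$. Write $\theta=\varepsilon D$, with $\theta$ as in \eqref{eq:trans}. The element $\theta z/z=-\varepsilon\tilde f_1$ is a unit, so $\varepsilon^{-1}\in\OO$. As $\theta u_j\in\mm$, we get $Du_j\in\mm$. By \eqref{eq:chart} and (A1), the residue of $(1:u)$ is a Darboux point. There are finitely many of these, so it is $K$-rational.

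We may now evaluate $w$ in the completion. We have $-\varepsilon\gamma\equiv\nu(z)$ modulo $\mm$. Suppose $w\ne0$. Let $w_i$ have least valuation, and let $\bar w\neq0$ be the residue of $w/w_i$. By \eqref{eq:trans}, the residue of $(\theta w)/w_i$ is $\nu(w_i)\bar w$. By \eqref{eq:w}, it is $\nu(z)R\bar w$. So the positive rational number $\nu(w_i)/\nu(z)$ is an exponent, contrary to (A2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leading}(1)]
Let $Z$ be an irreducible invariant subvariety over $K$ with $0<\dim Z<n$. Suppose $G\in I(Z)$ has leading form $G^*$. Since $d\ge2$, the polynomial $v_PG^*$ is either zero or the leading form of $\delta G$. So the ideal of leading forms of $I(Z)$ is stable under $v_P$, and so are its minimal primes. It defines a cone of dimension $\dim Z$. By (A3), $Z$ is a curve.

Let $a$ be the generic point of $Z$, and let $\nu$ be any place of $K(Z)$ at which $a$ has a pole. By (A1),
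\[
\min_j\nu(\delta a_j)=d\min_j\nu(a_j)<\min_j\nu(a_j).
\]
Hence $\nu$ is transverse, by Lemma \ref{lem:trans}(2). By Lemma \ref{lem:pole}, every branch of $Z$ at infinity is a separatrix. Thus $Z$ is the Zariski closure of one of the $N$ separatrices. Each separatrix meets the hyperplane at infinity simply, so we also obtain
\begin{equation}\label{eq:deg}
\deg Z\le N .
\end{equation}
The separatrices, and hence their closures, are defined over the algebraic closure of the differential field generated by the coefficients. They do not depend on $K$. So for every $K$, a solution off these curves is generic or algebraic over $K$. This is strong minimality.
\end{proof}

\subsection{Relations between solutions}

An affine map $\Phi(x)=Ax+\beta$ with $A$ invertible is a \emph{symmetry} of $f$ if it sends solutions to solutions, that is, if
\begin{equation}\label{eq:sym}
A'x+\beta'+Af(x)=f(Ax+\beta).
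\end{equation}

\begin{lemma}\label{lem:sym}
If $P$ is admissible, then $\Phi\mapsto A$ embeds the group of symmetries of $f$ in the finite group $\Aut(P)$.
\end{lemma}

\begin{proof}
The terms of degree $d$ in \eqref{eq:sym} give $A\in\Aut(P)$. If $A=I$, those of degree $d-1$ give $dP(x)\beta=0$. Putting $x=\beta$ gives $P(\beta)=0$ by Euler's identity, so $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leading}(2)]
By part (1) and the hypothesis, none of the systems has an invariant hypersurface.

First let $r=2$. Let $a,b$ be dependent generic solutions of systems $f,g$ of degrees $d,e$. By part (1) they are interalgebraic over $K$. So the systems have the same dimension $n$, and $E=K(a,b)$ is finite over both $K(a)$ and $K(b)$.

Let $\tau\in K[a]$ be irreducible, and let $\nu$ extend the $\tau$-adic valuation to $E$. Since $\tau\nmid\delta\tau$, Lemma \ref{lem:trans}(1) shows that $\nu$ is transverse. Its residue field has transcendence degree $n-1\ge1$ over $K$, and the same is then true of $\nu|_{K(b)}$. By Lemma \ref{lem:pole}, $b$ has no pole at $\nu$. Hence $b$ is integral over $K[a]$. Symmetrically, $a$ is integral over $K[b]$.

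So $K[a]$, $K[b]$ and the differential ring $K[a,b]$ have the same integral closure $\mathcal B$ in $E$. By Seidenberg's theorem \cite{Sei}, a derivation of a finitely generated domain over a field of characteristic zero preserves its normalization. Thus $\delta\mathcal B\subset\mathcal B$. If a height one prime $\mathfrak p$ of $\mathcal B$ were ramified over $(\tau)$, we would get $\delta\tau\in\mathfrak p\cap K[a]=(\tau)$, which is false. By purity of the branch locus, $\mathcal B$ is finite \'etale over $K[a]$. Affine space is simply connected, so $\mathcal B=K[a]$. Symmetrically, $\mathcal B=K[b]$.

Thus $b=\Phi(a)$ for a polynomial automorphism $\Phi$ over $K$. In the identity $g(\Phi(a))=\delta(\Phi(a))$, the left side has degree $e\deg\Phi$ by (A1), while the right side has degree at most $\deg\Phi+d-1$. This and the symmetric statement give
\[
(e-1)\deg\Phi\le d-1,\qquad (d-1)\deg\Phi^{-1}\le e-1 .
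\]
Therefore $\Phi$ is affine.

In general, we may assume that $a_1,\dots,a_r$ is a minimal dependent subfamily. Then $a_1,a_2$ are generic and dependent over $K(a_3,\dots,a_r)^{\alg}$. So $a_2=\Phi(a_1)$ for an invertible affine map $\Phi$ taking $f_1$ to $f_2$. The set of all such maps is definable over $K$, and it is finite by Lemma \ref{lem:sym}. Hence $\Phi$ is defined over $K$.
\end{proof}

\section{Strong minimality of almost all systems}\label{sec:sys}

\subsection{A first example}

\begin{example}
Let $P=(x_2^d,x_3^d,x_1^d)$ with $d\geq 2$. Condition (A1) is clear. At a nonzero solution of $P(c)=c$, the eigenvalues of $dP(c)$ are $d,d\zeta,d\zeta^2$, with $\zeta$ a primitive cube root of unity. So the exponents are not real. Condition (A3) is Jouanolou's theorem \cite{Jou} that the associated foliation of $\PP^2$ has no invariant curve. Hence Theorem \ref{thm:leading} applies to every system
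\[
x_1'=x_2^d+g_1,\qquad x_2'=x_3^d+g_2,\qquad x_3'=x_1^d+g_3,
\]
where the $g_i$ are arbitrary polynomials of degree less than $d$ over any differential field.
\end{example}

\subsection{Admissibility from the Galois group}

\begin{prop}\label{prop:galois}
Let $P$ be defined over a field $k$, and suppose that:
\begin{enumerate}
\item[(i)] $P$ satisfies \textup{(A1)}. At each Darboux point the exponents are nonzero and distinct, with nonzero sum. Different Darboux points give different sums.
\item[(ii)] $\Gal(k^{\alg}/k)$ is transitive on the pairs consisting of a Darboux point and an ordering of its exponents.
\end{enumerate}
Then $P$ is admissible and $\Aut(P)$ consists of scalars.
\end{prop}

\begin{proof}
The exponents are all conjugate and are not all equal. So none is rational, and (A2) holds.

Suppose (A3) fails. Then $n\ge3$, and the foliation of $\PP^{n-1}$ defined by $v_P$ has a proper irreducible invariant subvariety $Y$ of positive dimension. Lemma \ref{lem:bott}, with $s=x$ and $\dot s=P$, shows that $Y$ contains a Darboux point $q$. In the chart of Section \ref{sec:crit}, the foliation is generated by a vector field over $k$ whose eigenvalues at $q$ are $-\gamma\rho$, where $\rho$ runs over the exponents and $\gamma\in k(q)$. This zero is nonresonant by \eqref{eq:indep}. By Lemma \ref{lem:axes}, $Y$ contains an axis at $q$, and the closure of that axis is a curve. By (ii), the closures of all $N(n-1)$ axes are curves. Let $C$ be their union. It has $n-1$ smooth branches at each Darboux point and is smooth elsewhere.

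Choose a hyperplane $\ell=0$ transverse to $C$ and missing the Darboux points. On the normalization of $C$ consider the form
\[
\frac{\ell(P)}{\ell}\cdot\frac{dy}{v_P(y)},
\]
where $y$ is any nonconstant rational function on the component in question. It does not depend on $y$. It has residue $1$ at each point of $\ell=0$, residue $-1/\rho$ on the axis belonging to an exponent $\rho$, and no other poles. Hence $\deg C=\sum1/\rho$, the sum being over all exponents at all Darboux points.

The trace of the adjugate of $dP-I$ has degree less than $n(d-1)$. So the Euler--Jacobi formula \cite[Chapter 5]{GH} for the equations $P(x)=x$ gives
\[
0=\sum_{P(c)=c}\tr\big((dP(c)-I)^{-1}\big)=-n+N-(d-1)\sum 1/\rho .
\]
Thus $\deg C=(N-n)/(d-1)$. A general linear combination of the forms $x_iP_j-x_jP_i$ vanishes at all Darboux points and on no component of $C$. B\'ezout's theorem gives
\[
\frac{d+1}{d-1}\,(N-n)\ \ge\ (n-1)N .
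\]
For $n\ge4$ this is false, since $(d+1)/(d-1)\le3$. For $n=3$ it reads $(d+1)(d+2)\ge2(d^2+d+1)$, which is false for $d\ge2$. This proves (A3).

An element $A\in\Aut(P)$ preserves exponents, so by (i) it fixes each Darboux point. Since $N>n$, two Darboux points lie in one eigenspace $V$ of $A$. Its eigenvalue $\alpha$ satisfies $\alpha^{d-1}=1$, so $P(V)\subset V$. By (A3), $V$ is the whole space.
\end{proof}

\begin{lemma}\label{lem:cover}
Condition \textup{(i)} holds on a dense open subset $\mathcal P$ of the space of leading forms. The finite \'etale cover $\mathcal Y\to\mathcal P$ parametrizing the pairs in \textup{(ii)} is geometrically irreducible.
\end{lemma}

\begin{proof}
The pairs $(P,q)$ with $P(q)$ proportional to $q$ form a vector bundle over $\PP^{n-1}$, of the same dimension as the space of forms. Consider the fibre over the coordinate point $[e_1]$, and its open subset $\gamma\neq0$. There $R=I-\gamma^{-1}(p_{ij})_{i,j\ge2}$, where the coefficients $p_{ij}$ of $x_1^{d-1}x_j$ in $P_i$ are unconstrained. So the conditions of (i) which concern one point fail only on a subset of smaller dimension. Moreover, the characteristic polynomial of a generic matrix has full symmetric Galois group, so the cover of this fibre given by ordering the exponents is irreducible. The connected group $\GL_n$ is transitive on $\PP^{n-1}$, so $\mathcal Y$ is irreducible.

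The triples $(P,q,q')$ with two distinct such points form a vector bundle over an irreducible base, again of the same total dimension. Over $([e_1],[e_2])$, varying $p_{22}$ changes the sum of the exponents at $[e_1]$ and not at $[e_2]$. So the two sums agree only on a subset of smaller dimension.
\end{proof}

\subsection{Curves and symmetries}

\begin{lemma}\label{lem:G}
There is a differential polynomial $\Delta$ over $\Q$ in the coefficients of $f$, not identically zero on constant coefficients, with the following property. If $P$ is admissible, $\Aut(P)$ consists of scalars, and $\Delta(f)\ne0$, then $f$ has no invariant curve and no symmetry other than the identity.
\end{lemma}

\begin{proof}
By including a factor in $\Delta$, we may assume that $q_1\ne0$ for every Darboux point $q$. Suppose there is an invariant curve. By \eqref{eq:deg}, the power series $z^Nx_1^ix_2^j$ with $i+j\le N$ are linearly dependent along some separatrix. So all maximal minors of the matrix of their coefficients vanish.

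Let $\mathcal I$ be the irreducible variety of pairs $(f,q)$. Where $R$ is invertible, $\delta q$ is obtained by implicit differentiation. By \eqref{eq:rec}, each minor is therefore a polynomial in the proper derivatives of the coefficients of $f$, with coefficients in $\Q(\mathcal I)$. These rational functions are regular wherever $q_1\gamma\ne0$ and no exponent is a nonnegative integer.

Now take the system $x_1'=x_1^d$, $x_j'=x_j^d-x_j$ for $j\ge2$, and the point $q=(1:\dots:1)$. All its exponents equal $1-d$, and its separatrix satisfies
\[
x_1=1/z,\qquad x_2^{1-d}=1-\exp(-z^{d-1}).
\]
Here $x_1,x_2$ are algebraically independent, so some minor is nonzero at this point of $\mathcal I$. Take the product of this minor over the $N$ Darboux points and clear denominators. Since $\mathcal I$ is irreducible, the result is not identically zero on constant coefficients. We include it and its denominator as factors of $\Delta$.

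By Lemma \ref{lem:sym}, a nontrivial symmetry has the form $\zeta x+\beta$ with $\zeta^{d-1}=1$ and $\zeta\ne1$. Let $f^{[d-1]}$ be the part of $f$ of degree $d-1$. Then \eqref{eq:sym} gives $(\zeta-1)f^{[d-1]}(x)=dP(x)\beta$. So $f^{[d-1]}$ and the $n$ partial derivatives of $P$ are linearly dependent. This is a proper Zariski closed condition, which one more factor of $\Delta$ excludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:systems}]
Suppose that $P$ satisfies (i) and (ii) over some field, and that $\Delta(f)\ne0$. By Proposition \ref{prop:galois} and Lemma \ref{lem:G}, the form $P$ is admissible and $f$ has no invariant curve and no nontrivial symmetry. All the conclusions then follow from Theorem \ref{thm:leading}, because an invertible affine map over $K$ relating two generic solutions of $f$ is a symmetry.

In case (c), these hypotheses hold by Lemmas \ref{lem:cover} and \ref{lem:G}. In case (a), they hold outside a thin set by the same lemmas and Fact \ref{fact:hilbert}.

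In case (b), condition (i) and $\Delta(f)\ne0$ hold on a nonempty Zariski open set. It remains to check (ii) over $\C(t)$. Let $S$ be the space of leading forms $P_s(t)$ of degree at most $e$ in $t$. Put
\[
\mathcal C=\{(s,t,y)\in S\times\A^1\times\mathcal Y: y\text{ lies over }P_s(t)\}.
\]
This is a smooth family of curves over $S$. In $\mathcal C\times_S\mathcal C$, the open set $t_1\ne t_2$ is dense. Since $e\ge1$, interpolation shows that this set is an affine bundle over an open subset of $(\A^1\times\mathcal Y)^2$. So $\mathcal C\times_S\mathcal C$ is irreducible, and the generic fibre of $\mathcal C\to S$ is geometrically irreducible. The fibres over a dense open subset of $S$ are then irreducible, which is (ii).
\end{proof}

For systems with complex constant coefficients we may take $K=\C$ in Theorem \ref{thm:leading}, and the finitely many affine equivalences are constant. The affine group has smaller dimension than the space of systems, so a general pair of systems is not affinely equivalent. This gives the multidimensionality asked for in \cite{J2}.

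\section{Strong minimality of almost all higher order equations}\label{sec:scalar}

\subsection{The criterion and an example}
Let $k\subset\C$, let $h,d\geq2$, and let $F\in k[x_0,\dots,x_h]$ have degree $d$ and leading form $H$. Subscripts on $F$ and $H$ denote partial derivatives. Put
\[
X=\{F=0\}\subset\A^{h+1},\qquad \Pi=\{F=F_h=0\},\qquad T=\sum_{i<h}x_{i+1}F_i .
\]
Let $\bar X\subset\PP^{h+1}$ be the closure of $X$, with homogeneous coordinates $(z:x_0:\dots:x_h)$. The equation defines a rational vector field $\delta$ on $X$ by $\delta x_i=x_{i+1}$ for $i<h$ and $\delta x_h=-T/F_h$. Define
\begin{align*}
\varphi(a)&=F(a,0,\dots,0), & M_a(\mu)&=\textstyle\sum_i F_i(a,0,\dots,0)\,\mu^i,\\
\chi(\lambda)&=H(1,\lambda,\dots,\lambda^h), & L_\lambda(\eta)&=\textstyle\sum_i H_i(1,\lambda,\dots,\lambda^h)\,\eta^i .
\end{align*}
Below, $a$ ranges over the roots of $\varphi$ and $\lambda$ over the roots of $\chi$. We call
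\[
p_a=(1:a:0:\dots:0),\qquad q_\lambda=(0:1:\lambda:\dots:\lambda^h)
\]
the \emph{special points}. Euler's identity gives $L_\lambda(\lambda)=0$. Consider the following conditions.
\begin{enumerate}
\item[(S1)] $H$ is absolutely irreducible and contains the monomial $x_h^d$. The variety $X$ is smooth, and $TF_{hh}$ vanishes identically on no component of $\Pi$.
\item[(S2)] $\varphi$ has $d$ distinct roots. Each $M_a$ has $h$ distinct roots, with nonzero sum. The Galois group of $\prod_aM_a$ over the splitting field of $\varphi$ is $(S_h)^d$.
\item[(S3)] $\chi$, which has degree $hd$, has Galois group $S_{hd}$ over $k$. Each $L_\lambda(\eta)/(\eta-\lambda)$ has $h-1$ distinct roots $\eta_1,\dots,\eta_{h-1}$, with Galois group $S_{h-1}$ over the splitting field of $\chi$. The monomial $x_0^{d-1}x_{h-1}$ occurs in $H$.
\end{enumerate}

\begin{lemma}\label{lem:special}
Assume \textup{(S1)--(S3)}. The special points are smooth points of $\bar X$ and nonresonant zeros of $\delta$. The eigenvalues at $p_a$ are the roots of $M_a$, and their $\Q$-span contains no root of $M_b$ for any other root $b$ of $\varphi$. The eigenvalues at $q_\lambda$ are $-\lambda$ and the $\eta_j-\lambda$, and their $\Q$-span contains no root of $\chi$ other than $\lambda$.
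\end{lemma}

\begin{proof}
Since $M_a$ and $L_\lambda$ have degree $h$, the homogenization of $F_h$ is nonzero at the special points. So $\bar X$ is smooth and $\delta$ is regular there. At $p_a$, the linear part of $\delta$ is the companion matrix of $M_a$. The assertions about $p_a$ follow from \eqref{eq:indep} and (S2).

Near $q_\lambda$, lift $\delta$ to the cone over $\bar X$ by $\delta z=0$, and use the coordinates $z,x_0,\dots,x_{h-1}$. On the line $q_\lambda$, the lift equals $\lambda$ times the radial field. Its Jacobian matrix there has as eigenvalues $0$ and the roots of $L_\lambda$. Passing to $\bar X$ removes one eigenvalue $\lambda$ and subtracts $\lambda$ from the others.

Suppose there is a nontrivial rational relation among $\lambda,\eta_1,\dots,\eta_{h-1}$. Transpositions show that the $\eta_j$ have equal coefficients in it. As $\lambda\ne0$, we get $\lambda+\sum\eta_j=r\lambda$ with $r\in\Q$. Thus $\lambda$ is a root of
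\[
H_{h-1}(1,Y,\dots,Y^h)+rY\,H_h(1,Y,\dots,Y^h)\in k[Y].
\]
This polynomial has degree at most $h(d-1)+1<hd$, so it is zero. Its coefficient of $Y^{h(d-1)+1}$ gives $r=0$, and its constant term contradicts the last clause of (S3). So $q_\lambda$ is nonresonant.

Finally, by (S3) the field $k(\lambda,\eta_1,\dots,\eta_{h-1})$ is linearly disjoint over $k(\lambda)$ from the splitting field of $\chi$. Since $hd\ge4$, the field $k(\lambda)$ contains no other root of $\chi$.
\end{proof}

At $q_\lambda$ we write $\xi_0$ for the linearizing coordinate with eigenvalue $-\lambda$. The divisor $z=0$ is invariant and smooth at $q_\lambda$, and $\delta(z/x_0)=-(x_1/x_0)(z/x_0)$. So its germ is $\xi_0=0$. After scaling $w=1/\xi_0$, the $\xi_0$-axis is a formal solution
\[
x=w+c_0(\lambda)+c_1(\lambda)w^{-1}+\cdots,\qquad w'=\lambda w .
\]
The coefficients of $w^{d-1}$ and $w^{d-2}$ in \eqref{eq:scalar} determine $c_0$ and $c_1$ in turn. Indeed, these unknowns appear with the factors $L_\lambda(0)$ and $L_\lambda(-\lambda)$, which are nonzero by nonresonance. Our last condition is
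\begin{enumerate}
\item[(S4)] $\mathcal R(F):=\sum_\lambda\lambda\,c_1(\lambda)\ne0$.
\end{enumerate}
Being symmetric in the roots of $\chi$, the quantity $\mathcal R$ is a rational function of the coefficients of $F$.

\begin{thm}\label{thm:scalarcrit}
Conclusions \textup{(1)--(3)} of Theorem \ref{thm:main} hold for all polynomials satisfying \textup{(S1)--(S4)}.
\end{thm}

\begin{example}
Take $(x''+1)^2+xx'+x^2=2$ over $\Q$. The form $H=x_2^2+x_0x_1+x_0^2$ is nondegenerate, and $X$ is smooth. The curve $\Pi$ is irreducible and $TF_{22}=4$ at its point $(1,1,-1)$. So (S1) holds.

We have $\varphi=a^2-1$ and $M_a=2\mu^2+a\mu+2a$, with discriminants $-15$ and $17$. This gives (S2). The polynomial $\chi=\lambda^4+\lambda+1$ has group $S_4$, and $L_\lambda=2\lambda^2\eta^2+\eta+\lambda+2$. This gives (S3).

Substitution yields $c_0=-2\lambda^2/(\lambda+2)$ and
\[
\lambda c_1=\frac{c_0^2-1}2=-\frac{2}{\lambda+2}+\frac2{(\lambda+2)^2}-\frac12 .
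\]
Since $\sum(\lambda+2)^{-1}=31/15$ and $\sum(\lambda+2)^{-2}=241/225$, we find $\mathcal R=-898/225$. So the equation is strongly minimal and its distinct nonconstant solutions are independent.
\end{example}

In the next two subsections we assume (S1)--(S4) and work over $\C$.

\subsection{Strong minimality}

\begin{lemma}\label{lem:nopole}
If $y$ is a solution of \eqref{eq:scalar}, then none of $y,\dots,y^{(h)}$ has a pole at a transverse valuation which is trivial on $\C$.
\end{lemma}

\begin{proof}
Otherwise $y^{(h)}$ has a pole of strictly greater order than the lower derivatives. Then the term $(y^{(h)})^d$ cannot cancel in \eqref{eq:scalar}.
\end{proof}

\begin{prop}\label{prop:noinv}
Every nonconstant solution has transcendence degree $h$ over $\C$.
\end{prop}

\begin{proof}
Suppose that $y$ is a solution and that the locus $Z$ of $(y,\dots,y^{(h)})$ has $0<\dim Z<h$. Then $\C(Z)=\C\langle y\rangle$ is a differential field. Apply Lemma \ref{lem:bott} to $\bar Z$ with
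\[
s=(z,x_0,\dots,x_{h-1}),\qquad \dot s=(0,x_1,\dots,x_h).
\]
By (S1), $s$ does not vanish on $\bar X$. The points where $\dot s$ is a multiple of $s$ are exactly the special points, so $\bar Z$ contains one of them.

If it contains $p_a$, its germ contains an axis. If it contains $q_\lambda$, its germ contains the $\xi_0$-axis, because $\bar Z\not\subset\{z=0\}$. In both cases Lemma \ref{lem:axes}(3) applies, and the closure of the axis is an invariant curve which is not at infinity. So we may assume that $Z$ is a curve.

Let $\nu$ be a place of $Z$ at infinity. By Lemmas \ref{lem:nopole} and \ref{lem:trans}(2), we have $\nu(\delta b)\ge\nu(b)$ for all $b$. So $y$ has a pole at $\nu$. Also $\delta\OO\subset\mm$, because $\OO=\C+\mm$. If $\lambda$ is the residue of $y'/y$, it follows by induction that $y^{(i)}/y$ has residue $\lambda^i$. Thus $\nu$ is centred at $q_\lambda$, and the corresponding branch is the $\xi_0$-axis.

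So the $\xi_0$-axis at some $q_\lambda$ is algebraic. Since $\chi$ is irreducible, this holds at every $q_\lambda$. By the preceding paragraph, the union of the closures of these axes has no other branches at infinity. The form $x_1\,dx_0$ is regular on the affine part of this curve and has residue $2\lambda c_1(\lambda)$ on the branch at $q_\lambda$. The residue theorem gives $\mathcal R(F)=0$, contrary to (S4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalarcrit}, conclusion (1)]
On $X\setminus\Pi$ the field $\delta$ is regular, and its only zeros are the nonresonant points $p_a$. By Proposition \ref{prop:noinv}, it has no proper invariant subvariety of positive dimension. By Fact \ref{fact:jaoui}, its generic type is minimal. Every solution other than the $d$ constant ones realizes this type.
\end{proof}

\subsection{Independence of solutions}
Let $E=\C(X)$, and write $x=x_0\in E$ for the generic solution.

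\begin{lemma}\label{lem:integral}
Let $y\in E^{\alg}$ solve an equation of order $h$ satisfying \textup{(S1)--(S4)}. Then $y,\dots,y^{(h)}$ are integral over $\C[X]$.
\end{lemma}

\begin{proof}
The variety $X$ is normal. By Lemma \ref{lem:nopole}, it suffices to verify the hypothesis of Lemma \ref{lem:trans}(1) at each prime divisor of $X$. A divisor not contained in $\Pi$ is not invariant, by Proposition \ref{prop:noinv}, so $D=\delta$ works. For a component of $\Pi$, take $D=F_h\delta$, which preserves $\C[X]$. Then $DF_h\equiv-TF_{hh}$ modulo $F_h$, and this is a unit by (S1). In particular $F_h$ is a uniformizer.
\end{proof}

For $u\in\C[X]$, let $\deg u$ be the least degree of a polynomial representing $u$. Since $H$ is irreducible, this is the order of the pole of $u$ along the divisor at infinity.

\begin{lemma}\label{lem:linear}
If $u,u',\dots,u^{(h)}\in\C[X]$ and $\deg u\le1$, then $u=cx+\beta$ with $c,\beta\in\C$.
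\end{lemma}

\begin{proof}
Otherwise $u=\beta+\sum_{i\le j}b_ix_i$ with $b_j\ne0$ and $j\geq1$. Differentiating $h+1-j$ times shows that $T/F_h\in\C[X]$. By (S1), this forces $\Pi=\emptyset$. Then $X\to\A^h$ is a connected finite \'etale cover of degree $d\ge2$, which is impossible.
\end{proof}

Let $p$ be a special point, with linearizing coordinates $\xi$ and eigenvalues $\mu$. Let $\mathcal H_p$ be the field of Hahn series $\sum_{\alpha\in\Q^h}b_\alpha\xi^\alpha$ over $\C$, with valuation $\omega$. Here $\Q^h$ is ordered lexicographically, and the exponent of $\xi_0$ comes first when $p=q_\lambda$. Give $\mathcal H_p$ the termwise derivation $\delta\xi^\alpha=\langle\alpha,\mu\rangle\xi^\alpha$. This field is algebraically closed and contains $\C[[\xi]]$. So there is a differential embedding $E^{\alg}\subset\mathcal H_p$ extending the expansion of $E$ at $p$. For $p=q_\lambda$ and $0\neq u\in\C[X]$, the first coordinate of $\omega(u)$ is $-\deg u$.

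Let $y\in\mathcal H_p$ be a nonconstant solution. Taking leading terms in \eqref{eq:scalar} gives two possibilities.
\begin{enumerate}
\item[(H1)] If $\alpha=\omega(y)<0$, then $y^{(i)}/y$ has residue $\langle\alpha,\mu\rangle^i$, and $\chi(\langle\alpha,\mu\rangle)=0$.
\item[(H2)] If $\omega(y)\ge0$, then the residue $b$ of $y$ is a root of $\varphi$, and $M_{b}(\langle\alpha,\mu\rangle)=0$ for $\alpha=\omega(y-b)$.
\end{enumerate}

\begin{lemma}\label{lem:trace}
Let $Y\subset E^{\alg}$ be a finite set of nonconstant solutions of \eqref{eq:scalar} which is stable under $\Gal(E^{\alg}/E)$. Then each $y\in Y$ has residue $a$ in $\mathcal H_{p_a}$, and
\[
\sum_{y\in Y}y=|Y|\,x .
\]
\end{lemma}

\begin{proof}
Let $u$ be the sum. By Lemma \ref{lem:integral}, $u,\dots,u^{(h)}\in\C[X]$. In $\mathcal H_{q_\lambda}$, (H1) and Lemma \ref{lem:special} show that each $y\in Y$ has either $\omega(y)\ge0$ or $\omega(y)=(-1,0,\dots,0)$. So $\deg u\le1$, and $u=cx+\beta$ by Lemma \ref{lem:linear}.

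In $\mathcal H_{p_a}$ we have $\omega(y)\ge0$ by integrality. By (H2) and Lemma \ref{lem:special}, the residue of $y$ is $a$. Hence $ca+\beta=|Y|a$ for each of the $d\ge2$ roots $a$ of $\varphi$. So $c=|Y|$ and $\beta=0$.
\end{proof}

\begin{prop}\label{prop:rigid}
The only nonconstant solution of \eqref{eq:scalar} in $E^{\alg}$ is $x$.
\end{prop}

\begin{proof}
Fix $a$ and work in $\mathcal H_{p_a}$. The functions $x-a,x',\dots,x^{(h-1)}$ are local coordinates at $p_a$. So each $\xi_i$ occurs in the linear part of $x$, and after scaling
\[
x=x(\xi)=a+\xi_1+\dots+\xi_h+(\text{higher terms}).
\]
For $s\in\C^h$ put $x_s=x(s_1\xi_1,\dots,s_h\xi_h)$. These are pairwise distinct solutions.

\emph{Step 1: every nonconstant solution $y\in E^{\alg}$ is $x_s$ for some $s\in(\C^\times)^h$.}
By Lemma \ref{lem:trace}, the elements $y-a,y',\dots,y^{(h)}$ have positive valuation. Substituting them into power series defines a homomorphism $\C[[\xi]]=\widehat\OO_{X,p_a}\to\mathcal H_{p_a}$ which sends $x$ to $y$ and commutes with $\delta$. The image of $\xi_i$ satisfies $\delta b=\mu_ib$, so by nonresonance it is $s_i\xi_i$ for some $s_i\in\C$. Thus $y=x_s$.

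If $s_i=0$, the derivation $\xi_i\,\partial/\partial\xi_i$ kills $\C\langle y\rangle$, and hence its algebraic closure. That closure contains $x$ by Proposition \ref{prop:noinv}, a contradiction.

\emph{Step 2: products of Galois-stable sets.}
Let $\Gamma=\{s\in(\C^\times)^h:x_s\in E^{\alg}\}$. By Step 1, the group $\mathcal G=\Gal(E^{\alg}/E)$ acts on the set $\Gamma$, and it fixes $1$. Let $S\subset\Gamma$ be finite and $\mathcal G$-stable. Then
\[
\prod_{s\in S}(V-x_s)=Q(V;x),
\]
where the coefficients of $Q$ are differential rational functions of $x$ over $\C$. For $r\in\Gamma$, the substitution $\xi\mapsto r\xi$ is a differential automorphism of the fraction field of $\C[[\xi]]$. So the roots of $Q(V;x_r)$ are the $x_{sr}$ with $s\in S$. Hence $Sr\subset\Gamma$, and $\sigma(Sr)=S\,\sigma(r)$ for all $\sigma\in\mathcal G$.

It follows that $\Gamma$ is closed under products. It also follows that multiplication by $[S]=\sum_{s\in S}[s]$ in the monoid ring $\Z[\Gamma]$ commutes with $\mathcal G$. In particular, every power $[S]^\ell$ is $\mathcal G$-invariant.

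\emph{Step 3: Schur's argument.}
Put $S^{(m)}=\{s^m:s\in S\}$. Let $M$ be the order of the torsion subgroup of the group generated by $S$. For $m$ prime to $M$, the map $s\mapsto s^m$ is injective on that group. So for a prime $\ell\nmid M$ we have $[S]^\ell\equiv[S^{(\ell)}]\pmod\ell$, and $S^{(\ell)}$ is $\mathcal G$-stable by Step 2. By iteration, $S^{(m)}$ is $\mathcal G$-stable for every $m\geq1$ prime to $M$.

Apply Lemma \ref{lem:trace} to $S^{(1+jM)}$ and take the coefficient of $\xi_i$. This gives
\[
\sum_{s\in S}s_i\,(s_i^M)^j=|S|\qquad\text{for all }j\ge0 .
\]
Geometric progressions with distinct ratios are linearly independent. So the sum of the $s_i$ over those $s\in S$ with $s_i^M=1$ equals $|S|$. It is a sum of at most $|S|$ roots of unity, so $s_i=1$ for every $s\in S$. This holds for each $i$, and every element of $\Gamma$ has a finite orbit. Hence $\Gamma=\{1\}$.
\end{proof}

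\begin{proof}[Proof of Theorem \ref{thm:scalarcrit}, conclusions (2) and (3)]
By strong minimality and Proposition \ref{prop:rigid}, any two distinct nonconstant solutions are independent. Fact \ref{fact:fjm} gives (2).

In (3), strong minimality makes $x$ and $y$ interalgebraic, so $G$ has order $h$. Let $e$ be its degree. Proposition \ref{prop:rigid} for $G$ shows that $y$ has no other conjugate over $\C\langle x\rangle$, so $y\in\C\langle x\rangle$. Symmetrically, $x\in\C\langle y\rangle$. By Lemma \ref{lem:integral},
\[
\mathcal B:=\C[x,\dots,x^{(h)}]=\C[y,\dots,y^{(h)}].
\]
By (S1), the ideal $\{b\in\mathcal B: b\,\delta\mathcal B\subset\mathcal B\}$ is generated by $F_h(x,\dots,x^{(h)})$, and also by $G_h(y,\dots,y^{(h)})$. Units of $\mathcal B$ have degree zero, so these two generators differ by a constant factor.

In $\mathcal H_{q_\lambda}$ we have $\omega(y)<0$, since $y\in\C[X]$ is nonconstant. Apply (H1) to $G$. The leading form of $G_h$ is nonzero at the special points of $G$ at infinity, so $\omega(G_h(y,\dots,y^{(h)}))=(e-1)\,\omega(y)$. Likewise $\omega(F_h)=(d-1)\,\omega(x)$. Hence $(e-1)\deg y=d-1$, and in particular $e\le d$. By symmetry $e=d$, so $\deg y=1$. Lemma \ref{lem:linear} finishes the proof.
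\end{proof}

\subsection{The criterion holds almost always}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:scalarcrit} and Fact \ref{fact:hilbert}, it suffices to verify (S1)--(S4) when the coefficients of $F$ are indeterminates over $k$. The conditions on Galois groups then persist outside a thin set. The other conditions are constructible, so they persist on a dense open set.

\emph{Condition} (S1). Only the last clause needs proof. At any point, the values of $F,F_h,F_{hh}$ are independent linear functions of the coefficients. The same holds for $F,F_h,T$ at any point off the $x_0$-axis. So for general $F$, the set $\Pi$ misses the $x_0$-axis and meets $\{TF_{hh}=0\}$ in dimension at most $h-2$. Its components have dimension at least $h-1$.

\emph{Condition} (S2). The polynomial $\varphi$ is generic of degree $d$. The $F_i(x_0,0,\dots,0)$, for $1\le i\le h$, are generic of degree $d-1$, and all these polynomials have disjoint sets of coefficients. By interpolation, the $dh$ values $F_i(a,0,\dots,0)$ can be taken as independent coordinates once the roots of $\varphi$ are adjoined. So the $M_a$ are independent generic polynomials with prescribed nonzero constant terms $\varphi'(a)$.

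\emph{Condition} (S3). The linear map $H\mapsto\chi$ is onto the polynomials of degree at most $hd$, so $\chi$ has group $S_{hd}$. Its kernel contains the forms
\[
\sum_{i=0}^{h-2}\varepsilon_i\,x_0^{d-2}(x_0x_{i+2}-x_1x_{i+1}).
\]
Adding such a form to $H$ adds $\sum\varepsilon_i(\eta^{i+1}-\lambda^{i+1})$ to $L_\lambda(\eta)/(\eta-\lambda)$. This is an arbitrary polynomial of degree at most $h-1$ vanishing at $\lambda$. Include the $\varepsilon_i$ and the coefficients of $\chi$ in a system of linear coordinates. Over the splitting field of $\chi$, the quotient $L_\lambda(\eta)/(\eta-\lambda)$ is then a generic polynomial of degree $h-1$ with the prescribed value $\chi'(\lambda)\ne0$ at $\lambda$. Its group is $S_{h-1}$.

\emph{Condition} (S4). The function $\mathcal R$ is affine in the coefficient of $x_0^{d-2}$, with slope $-\sum_\lambda\lambda/L_\lambda(-\lambda)$. The parameter $\varepsilon_0$ above adds $4\varepsilon_0\lambda^2$ to $L_\lambda(-\lambda)$ and does not change $\chi$. As $\varepsilon_0\to\infty$, the slope is asymptotic to $-(4\varepsilon_0)^{-1}\sum_\lambda1/\lambda$. This is nonzero for generic $\chi$, so $\mathcal R$ is not identically zero.

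The density statement is the case $k=\Q$, together with the estimate in Fact \ref{fact:hilbert}.
\end{proof}

\section{The exceptional set}\label{sec:exc}

Our theorems depend on the eigenvalues at singular points having a large Galois group. In a family where they are rational functions of the parameters, every rational member can be exceptional.

\begin{example}\label{ex:fail}
Consider
\[
x_1'=x_1\big((a-1)x_1+bx_2\big),\qquad x_2'=x_2\big(ax_1+(b-1)x_2\big),\qquad x_1x_2(x_1-x_2)\ne0 ,
\]
with $a,b\in\C$. If none of $a$, $b$, $a+b$ is rational, then (A1) holds and the exponents are $1/(1-a)$, $1/(1-b)$ and $1/(a+b-1)$. The system is then strongly minimal by Theorem \ref{thm:leading}, the three excluded lines being its invariant curves. If $a,b\in\Q$, a power of $x_1^{1-b}x_2^{1-a}(x_2-x_1)^{a+b-1}$ is a nonconstant rational first integral. So no member with rational parameters is strongly minimal.
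\end{example}

For coefficients depending polynomially on $t$, Theorem \ref{thm:systems}(b) confines the exceptions to a proper algebraic subset. For constant coefficients we have shown only that they form a thin set.

\begin{ques}
Fix $h,d\ge2$. Are the equations \eqref{eq:scalar} with complex coefficients which fail to be strongly minimal contained in a proper Zariski closed set?
\end{ques}

In Example \ref{ex:fail}, strongly minimal members appear as soon as one allows quadratic irrationalities. We do not know whether something similar always happens.

\begin{ques}
Suppose that a family of vector fields is defined over $\Q^{\alg}$, and that its generic member has minimal generic type. Must the same be true of some member defined over $\Q^{\alg}$?
\end{ques}

Jaoui's question on internal structure also concerns vector fields on the complement of a hyperplane section in an arbitrary smooth projective variety. We have not treated that case.

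\end{document}
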